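\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\tT}{\widetilde{\mathbf{T}}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\wt}{wt}

\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Formal groups and toric fibers]{Formal groups and the displaceability of toric fibers}
\author{Claude}
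\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, in every dimension and with no Fano assumption, which Lagrangian torus fibers of a compact toric manifold become stably displaceable when each facet of the moment polytope is repeated sufficiently many times. The fibers which never do so are exactly those for which the critical point equation of the superpotential can be solved in some formal group over some non-Archimedean field. The displacing isotopies are constructed from the nilpotence theorem of stable homotopy theory and a Cauchy-Riemann equation with feedback.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Consider a compact toric K\"ahler manifold $(X,\omega)$ of complex dimension $n$, with moment polytope $P$, and a Lagrangian fiber $\T$ of its moment map. Write $v_1,\ldots,v_d\in\Z^n$ for the primitive generators of the fan and $D_1,\ldots,D_d$ for the toric prime divisors. Let $\beta_i\in\pi_2(X,\T)$ be the basic disk class meeting $D_i$, and put $\lambda_i=\int_{\beta_i}\omega$. The open Gromov-Witten invariants of $\T$ are the coefficients of the superpotential $W=\sum_\beta n_\beta Z_\beta$. One of the main reasons for computing $W$ is to decide whether $\T$ is {\em displaceable}, that is, whether a Hamiltonian isotopy moves $\T$ off itself. As usual, $\T$ is called {\em stably displaceable} if $\T\times S^1$ is displaceable in $X\times T^*S^1$.

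Much is known about obstructions. Cho-Oh \cite{CO} and Fukaya-Oh-Ohta-Ono \cite{FOOO,FOOO2} showed that critical points of $W$ and of its bulk deformations give non-displaceable fibers; Entov-Polterovich \cite{EP} obtained such fibers from quasi-states. Chan and Lau \cite{ChL} computed $W$ for all semi-Fano toric surfaces, and their formula was used in \cite{FOOO5} to find a continuum of non-displaceable tori in a cubic surface. The computation was extended to all semi-Fano toric manifolds in \cite{CLLT}. A bulk deformation by divisors multiplies each leading term $Z_{\beta_i}$ by a unit. If $x_i$ denotes the value of the resulting term, the critical point equation of the leading part of $W$ becomes
\begin{equation}\label{crit}
\sum_{i=1}^d x_iv_i=0,\qquad \val(x_i)=\lambda_i .
\end{equation}
By \cite{FOOO2}, and by the gauged Floer theory of Woodward \cite{W}, a solution over the complex Novikov field makes $\T$ non-displaceable.

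Far less is known in the opposite direction. The standard tools are the probes of McDuff \cite{M} and the extended probes of Abreu-Borman-McDuff \cite{ABM}. They require special segments in $P$, and they leave open sets of fibers undecided. What has been missing is a way to turn the unsolvability of an equation such as \eqref{crit} into an isotopy.

This paper provides one, after two changes. The first is to replace the addition in \eqref{crit} by an arbitrary formal group law. Let $\KK$ be a field which is complete for a valuation $\val:\KK\to\R\cup\{\infty\}$. Any characteristic and any residue characteristic are allowed. A one-dimensional commutative formal group law $F$ over the valuation ring makes the maximal ideal $\mathfrak m$ into an abelian group $F(\mathfrak m)$.

\begin{defn}\label{def_bal}
The fiber $\T$ is {\em formally balanced} if, for some $\KK$ and $F$, there is a homomorphism $x:H^2(X;\Z)\to F(\mathfrak m)$ with $\val x(D_i)=\lambda_i$ for all $i$. Equivalently, there are $x_i\in\KK$ with $\val(x_i)=\lambda_i$ and
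\begin{equation}\label{fcrit}
y_j(x):=[v_1^j]_F(x_1)+_F\cdots+_F[v_d^j]_F(x_d)=0,\qquad j=1,\ldots,n.
\end{equation}
\end{defn}

The second change is to repeat the facets of $P$. Recall that $X$ is a symplectic quotient $\C^d/\!/K$ by a torus $K$, and $\T=\tT/K$ where $\tT=\{\pi|z_i|^2=\lambda_i \text{ for all } i\}$.

\begin{defn}
For $r\geq1$, let $X^{(r)}$ be the symplectic quotient of $(\C^d)^r$ by the diagonal action of $K$, at the level containing $\tT^r$. Put $\T^{(r)}=\tT^r/K$.
\end{defn}

This is the iterated simplicial wedge construction of toric topology \cite{BBCG}. The result is a compact toric manifold with the same $H^2$, the same K\"ahler cone and the same divisor classes as $X$, each $D_i$ now occurring $r$ times. It is Fano or semi-Fano whenever $X$ is, and the basic disks of $\T^{(r)}$ have the same areas $\lambda_i$. Our main result is the following.

\begin{thm}\label{main}
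Let $\T$ be a Lagrangian torus fiber of a compact toric manifold $X$.
\begin{enumerate}[(1)]
\item If $\T$ is not formally balanced, then $\T^{(r)}$ is stably displaceable in $X^{(r)}$ for all sufficiently large $r$.
\item If $\T$ is formally balanced, then $\T^{(r)}$ is not stably displaceable for any $r\ge1$.
\end{enumerate}
\end{thm}

The principal assertion is (1), and (2) shows that its hypothesis is optimal. Thus formal groups account for every obstruction to stable displacement which depends only on the set of pairs $(D_i,\lambda_i)$ and not on their multiplicities.

Both parts pass through a Borsuk-Ulam problem on the compactified space of holomorphic disks bounded by $\tT$. If \eqref{fcrit} has no solution, an Euler class vanishes in complex cobordism, and the nilpotence theorem of Devinatz-Hopkins-Smith \cite{DHS} converts this into a nowhere zero equivariant map. We use that map as a feedback rule in the Cauchy-Riemann equation, so that all long solutions have positive area. A duality argument then gives a nonlocal perturbation of the action functional with no critical point. Finally, the additional copies of $\C^d$ realize this perturbation by an ordinary Hamiltonian.

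Several ingredients have well-known origins. The use of equivariant cohomology and monomial ideals follows Givental \cite{Gi}, and working upstairs in $\C^d$ follows \cite{Gi,W}. Part (2) starts from Gromov's inhomogeneous $\dbar$-equation \cite{Gr}. The duality between Lyapunov functions and invariant measures is Sullivan's \cite{S}; Laudenbach and Sikorav \cite{LS} applied it to displacement in a finite-dimensional setting. Nonlocal action functionals are studied in \cite{AFS}. For chromatic methods in Floer theory see Abouzaid-Blumberg \cite{AB}, and for a recent arithmetic source of non-displaceable tori in $\mathbb{P}^2$ see \cite{Ar}.

The fibers of $X^{(r)}$ not of the form $\T^{(r)}$ are easily displaced. So Theorem \ref{main} identifies the limit of the whole stably non-displaceable locus.

\begin{cor}\label{cor_poly}
Let $\mathcal N_r\subset P^{\mathrm{int}}$ be the set of points whose fiber $\T^{(r)}$ is not stably displaceable. These closed sets decrease to the formally balanced locus $\mathcal N$. The intersection of $\mathcal N$ with any compact polytope in $P^{\mathrm{int}}$ is a finite union of polytopes, and any compact subset of $P^{\mathrm{int}}\setminus\mathcal N$ is disjoint from $\mathcal N_r$ for large $r$.
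\end{cor}

When the areas are comparable, the ordinary superpotential already gives the answer, provided that all fields are admitted.

\begin{cor}\label{cor_add}
Suppose $\max_i\lambda_i<2\min_i\lambda_i$. Then $\T^{(r)}$ is stably displaceable for large $r$ if and only if \eqref{crit} has no solution over any $\KK$.
\end{cor}

\begin{remark}
We do not prove that $r=1$ suffices in Theorem \ref{main}(1), and we give no bound for $r$. In this respect the theorem falls short of a classification for each individual $X$. See Section \ref{discuss}.
\end{remark}

Section \ref{review} fixes notation and describes the spaces of disks. Section \ref{topology} solves the Borsuk-Ulam problem. Parts (2) and (1) of Theorem \ref{main} are proved in Sections \ref{rigid} and \ref{flexible} respectively. Section \ref{comments} contains the proofs of the corollaries, an example and some discussion.

\section{Toric manifolds and holomorphic disks}\label{review}

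\subsection{Toric manifolds as quotients}\label{quot}
On $\C^d$ we write $J$ for multiplication by $\sqrt{-1}$, $\langle\,,\rangle$ for the real inner product, and $\omega=\langle J\cdot,\cdot\rangle$. Hamilton's equation is $J\dot\gamma=\nabla H$; on a cotangent bundle it is $\dot w=\partial_pH$, $\dot p=-\partial_wH$. Put
$$\rho_i=\sqrt{\lambda_i/\pi},\qquad \rho=\Big(\sum_i\rho_i^2\Big)^{1/2},\qquad\lambda_{\min}=\min_i\lambda_i,\qquad\lambda_{\max}=\max_i\lambda_i.$$

The group $K$ is the kernel of the map $T^d\to T^n$ defined by the $v_i$. It is a torus with character group $H^2(X;\Z)$, and it acts on $z_i$ by the character $D_i$. If $(z_{ij})\in(\C^d)^r$ lies in the level set defining $X^{(r)}$, then the vector with coordinates $(r^{-1}\sum_j|z_{ij}|^2)^{1/2}$ lies in the level set defining $X$ and has the same stabilizer. Hence $X^{(r)}$ is smooth and compact. By the first form of Definition \ref{def_bal}, $\T^{(r)}$ is formally balanced if and only if $\T$ is.

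Invariant Hamiltonians descend to a symplectic quotient, and Hamiltonians on the quotient lift to invariant ones. So $\T^{(r)}$ is displaceable, or stably displaceable, exactly when $\tT^r$ is so by a $K$-invariant Hamiltonian. In particular these properties pass from $\T^{(r)}$ to $\T^{(r+1)}$.

By the theorems of Lazard and Quillen, formal group laws are classified by homomorphisms out of $MU_*=\Z[a_1,a_2,\ldots]$, where $\deg a_j=2j$.

\begin{lem}\label{trunc}
Suppose $\T$ is formally balanced and $(N+1)\lambda_{\min}>\lambda_{\max}$. Then $F$ can be chosen with $a_j=0$ for all $j\ge N$.
\end{lem}

\begin{proof}
The $D_i$ with $v_i$ outside a fixed maximal cone form a basis of $H^2(X;\Z)$. Every other $x_i$ is a universal power series in the corresponding elements of $\mathfrak m$. Its terms of degree at most $N$ involve only the $a_j$ with $j<N$, and all other terms have valuation greater than $\lambda_{\max}$. Keep the values on the basis, set $a_j=0$ for $j\ge N$, and recompute the other $x_i$. Their valuations do not change.
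\end{proof}

\subsection{The space of holomorphic disks}
Let $\Delta$ be the open unit disk, with coordinate $\zeta$. Let $\mathcal B_j$ be the space of Blaschke products of degree at most $j$, including the unimodular constants, with the topology of locally uniform convergence.

\begin{lem}\label{schur}
There are $S^1$-equivariant homeomorphisms $\Psi:S^{2j+1}\to\mathcal B_j$ compatible with the inclusions on both sides.
\end{lem}

\begin{proof}
For a unit vector $(q_0,q')\in\C\times\C^j$ put $\Psi=q_0$ if $q'=0$. Otherwise define inductively
$$\Psi(q_0,q')=\frac{q_0+\zeta B'}{1+\bar q_0\zeta B'},\qquad B'=\Psi(q'/|q'|).$$
This is equivariant, and it is continuous because $|\Psi-q_0|\le(1-|q_0|^2)/(1-|\zeta|)$. It is bijective by Schur's algorithm: a nonconstant $B$ determines $q_0=B(0)$ and $B'=\zeta^{-1}(B-q_0)/(1-\bar q_0B)$, a Blaschke product of degree one less.
\end{proof}

The holomorphic disks bounded by $\tT$ are the maps $(\rho_iB_i)_i$, where $B=(B_1,\ldots,B_d)$ is a tuple of finite Blaschke products \cite{CO}. The area of such a disk is $\wt(B)=\sum_i\lambda_i\deg B_i$. We call the numbers $\lambda\cdot k$, $k\in\N^d$, {\em weights}; they form a closed discrete set. Define
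$$\cQ_b=\{B:\wt(B)\le b\}\cong\bigcup_{\lambda\cdot k\le b}\ \prod_{i=1}^d S^{2k_i+1}.$$
This is a compact free $T^d$-space, and $\cQ_b/K$ is a finite complex of dimension at most $2b/\lambda_{\min}+n$. For $k\in\N^d$ let $V_k=\bigoplus_i\C^{k_i}$, with $K$ acting on the $i$th summand by $D_i$. Its complex dimension is $|k|=\sum_i k_i$. We also write $V_k$ for the associated vector bundle over $\cQ_b/K$.

\subsection{Disks with poles}\label{poles}
From now on, a {\em disk} is a map $u\in W^{1,2}(\Delta,\C^d)$ whose boundary trace lies in $\tT$ almost everywhere. Its area is $\omega(u)=\int u^*\omega$. On any plane domain,
\begin{equation}\label{energy}
\omega(u)=\tfrac12\|du\|_{L^2}^2-2\|\dbar u\|_{L^2}^2 .
\end{equation}

Fix $k\in\N^d$, and identify $c\in V_k$ with the principal part $c(\zeta)=(\sum_{j=1}^{k_i}c_{ij}\zeta^{-j})_i$. Choose a smooth function $\chi$ supported in $\{|\zeta|<1/2\}$ and equal to $1$ near $0$, and put $p_c=(1-\chi)c(\zeta)$. For a tuple $B$ write
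\begin{equation}\label{split}
(\rho_i\zeta^{-k_i}B_i)_i=c_B(\zeta)+f_B,\qquad u_B=p_{c_B}+f_B,
\end{equation}
with $c_B\in V_k$ and $f_B$ holomorphic. All of these depend equivariantly and continuously on $B$, in the locally uniform topology.

\begin{lem}\label{classify}
Every disk with $\dbar u=\dbar p_c$ equals $u_B$ for some $B$ with $c_B=c$. Moreover $\omega(u)=\wt(B)-\lambda\cdot k$ and $|c|\le\rho$.
\end{lem}

\begin{proof}
The map $f=u-p_c$ is holomorphic. So $B_i=\rho_i^{-1}\zeta^{k_i}(c(\zeta)+f)_i$ is holomorphic, with finite Dirichlet integral and unimodular boundary values. It is therefore inner. By Frostman's theorem, an inner function which is not a finite Blaschke product takes almost every value in $\Delta$ infinitely often, and then its Dirichlet integral is infinite. Hence $B_i$ is a finite Blaschke product. The last two claims follow from Stokes' theorem and Parseval's identity.
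\end{proof}

\section{Formal groups and a Borsuk-Ulam problem}\label{topology}

The space $\cQ_b/T^d$ is a subcomplex of $(\C P^\infty)^d$. Its complex cobordism ring is $MU_*[[x_1,\ldots,x_d]]/\fa_b$, where $x_i$ is the Euler class of the $i$th character and $\fa_b$ is generated by the monomials $x^k$ with $\lambda\cdot k>b$. The series $y_j$ in \eqref{fcrit}, formed with the universal formal group law, is the Euler class of the $j$th component of $T^d\to T^n$. Thus $y_j$ vanishes on $\cQ_b/K$. The Euler class of $V_k$ is $x^k$.

\begin{prop}\label{BU}
The following are equivalent.
\begin{enumerate}[(i)]
\item $\T$ is not formally balanced.
\item For some $k$ there is a continuous $K$-equivariant map $\cQ_{\lambda\cdot k}\to V_k\setminus\{0\}$.
\item For some $k$ the class $x^k$ vanishes in $MU^*(\cQ_{\lambda\cdot k}/K)$.
\end{enumerate}
\end{prop}

\subsection{Facts from homotopy theory}
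A real vector bundle $V$ over a finite complex $Y$ has a stable cohomotopy Euler class $e(V):Y^{-V}\to\Sph$, a map from the Thom spectrum of $-V$ to the sphere spectrum. It is multiplicative. For complex $V$, its image in $MU$ corresponds under the Thom isomorphism to the usual Euler class.

\begin{thm}[{\cite[Part II, \S4]{CJ}}]\label{meta}
If $e(V)=0$ and $\dim Y<2(\operatorname{rank}_\R V-1)$, then $V$ has a nowhere zero section.
\end{thm}

Call a map of spectra {\em $MU$-null} if it becomes null after smashing with $MU$. We need the asymptotic form of the nilpotence theorem, which is due to Hopkins and Smith.

\begin{thm}[{\cite{DHS}; see \cite[Proposition 3.28 and Theorem 3.30]{Ma}}]\label{nil}
For every $\epsilon>0$ the following holds for all sufficiently large $N$. Let $Z$ be a finite spectrum with no cells above dimension $N$. Then a map $Z\to\Sph$ which factors through a composite of at least $\epsilon N$ $MU$-null maps is null.
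\end{thm}

In \cite{Ma} this is stated one prime at a time, but only finitely many primes matter. Indeed, at $p$ such a map factors through the $\lceil\epsilon N\rceil$th smash power of the fiber of $\Sph_{(p)}\to BP$. That power has no cells below dimension $(2p-3)\epsilon N$, which exceeds $N$ once $(2p-3)\epsilon>1$.

\begin{lem}\label{diag}
Let $a=\lambda\cdot k$, and let $a'$ be the smallest weight greater than $a$. For $l\ge1$ and $b\ge a$ there is a map $f:\cQ_b/K\to(\cQ_b/K)^l$ which pulls $V_k\times\cdots\times V_k$ back to $V_{lk}$, and such that at most $b/a'$ coordinates of any point of its image lie outside $\cQ_a/K$.
\end{lem}

\begin{proof}
Take a cellular approximation of the diagonal $\C P^\infty\to(\C P^\infty)^l$. Its components are homotopic to the identity, so they lift to $S^1$-equivariant self-maps of $S^\infty$. Apply these to each $B_i$, using Lemma \ref{schur}. We get equivariant maps $f_1,\ldots,f_l$ with $\sum_j\wt f_j(B)\le\wt(B)$. Let $f$ be the induced map on quotients.
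\end{proof}

\subsection{Proof of Proposition \ref{BU}}
The implication (ii)$\Rightarrow$(iii) is clear.

\begin{proof}[Proof of (i)$\Rightarrow$(ii)]
Let $\mathcal R$ be the completion of $MU_*[x_1^{\pm1},\ldots,x_d^{\pm1}]$ for the norm
$$\Big\|\sum_k b_kx^k\Big\|=\max\{e^{-\lambda\cdot k}:b_k\neq0\}.$$
It is a Banach ring containing $MU_*[[x]]$. Suppose the ideal $(y)=(y_1,\ldots,y_n)$ of $\mathcal R$ is proper. Then so is its closure. Every nonzero commutative Banach ring has a bounded multiplicative seminorm \cite[Theorem 1.2.1]{B}. So we get a norm-nonincreasing homomorphism from $\mathcal R$ to a complete valued field which kills all the $y_j$. It sends $MU_*$ into the unit ball, so the field is non-Archimedean. The bounds for $x_i$ and $x_i^{-1}$ give $\val(x_i)=\lambda_i$. This contradicts (i).

Hence $1=\sum_j g_jy_j$ in $\mathcal R$. Discard the terms of norm at most $1$ from each $g_j$, leaving Laurent polynomials, and clear denominators. We obtain $k\in\N^d$ with
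\begin{equation}\label{ideal}
x^k\in(y)+\fa_{\lambda\cdot k}\quad\text{in }MU_*[[x]].
\end{equation}
This property survives multiplication by any monomial. Increasing a coordinate $k_i$ with $\lambda_i=\lambda_{\min}$, we may therefore assume that $a:=\lambda\cdot k\le\frac32\lambda_{\min}|k|$. Then
\begin{equation}\label{dim}
\dim\cQ_{la}/K\le3l|k|+n,\qquad\operatorname{rank}_\R V_{lk}=2l|k|.
\end{equation}
By Theorem \ref{meta}, it suffices to show that $e(V_{lk})$ vanishes over $\cQ_{la}/K$ for large $l$.

Let $I$ be the fiber of $\Sph\to MU$. Regard $I\to\Sph$ as a decreasingly filtered spectrum, equal to $\Sph$ in filtration at most $0$, to $I$ in filtration $1$, and to zero above. Let $\cdots\to I_2\to I_1\to I_0=\Sph$ be its $l$th smash power as a filtered spectrum. We claim that $I_{j+1}\to I_j$ is $MU$-null for each $j\ge0$. The map $MU\wedge I\to MU$ is null as a module map, because $MU\to MU\wedge MU$ splits. So $MU\wedge(I\to\Sph)$ is the sum of the unit filtered $MU$-module, which vanishes in positive filtration, and a filtered module concentrated in filtration $1$. The shift map of the latter is null, and it stays null after tensoring with any filtered module. Expanding the $l$th power proves the claim.

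Put $Z=(\cQ_{la}/K)^{-V_k}$ and $Z'=(\cQ_a/K)^{-V_k}$. By \eqref{ideal}, the restriction of $e(V_k)$ to $Z'$ lifts to $I$. This gives a filtered map $(Z'\to Z)\to(I\to\Sph)$, and we take its $l$th smash power. Every point in the image of the map $f$ of Lemma \ref{diag}, with $b=la$, has at least $s=\lceil(1-a/a')l\rceil$ coordinates in $\cQ_a/K$. Hence $e(V_{lk})$ factors through $I_s\to\Sph$. Now $s$ grows linearly with $l$, and the dimension grows at most linearly by \eqref{dim}. So $e(V_{lk})=0$ for large $l$ by Theorem \ref{nil}.
\end{proof}

\begin{proof}[Proof of (iii)$\Rightarrow$(i)]
Put $a=\lambda\cdot k$ and choose $a''$ with $a<a''<a'$. For $b=la''$, the class $x^k$ lifts to $MU^*(\cQ_b/K,\cQ_a/K)$, and every point in the image of $f$ has a coordinate in $\cQ_a/K$. Therefore
\begin{equation}\label{power}
x^{lk}=0\quad\text{in }MU^*(\cQ_{la''}/K)\quad\text{for all }l\ge1.
\end{equation}
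Suppose that $\T$ is formally balanced. Choose $N$ and $F$ as in Lemma \ref{trunc}, and let $E=MU/(a_N,a_{N+1},\ldots)$. This is an $MU$-module spectrum \cite[Chapter V]{EKMM} with Noetherian coefficients $E_*=\Z[a_1,\ldots,a_{N-1}]$. The solution of \eqref{fcrit} gives a homomorphism $E_*[[x]]/(y)\to\KK$. Choose $\epsilon>0$ with $(1+\epsilon)a<a''$, and rational numbers $\lambda_i'\in[\lambda_i,(1+\epsilon)\lambda_i]$. Define $\cQ'_b\subset\cQ_b$ and $\fa'_b$ using $\lambda'$ in place of $\lambda$.

Call an inverse system of abelian groups $(M_b)_{b\in\R}$ {\em negligible} if, for some $C$, all the maps $M_{b+C}\to M_b$ vanish. Negligible systems are closed under subobjects, quotients and extensions. Let $K_j$ be the kernel of the first $j$ components of $T^d\to T^n$, and let $A_j=E_*[[x]]/(y_1,\ldots,y_j)$. We claim that
$$A_j/\fa'_bA_j\longrightarrow E^*(\cQ'_b/K_j)$$
has negligible kernel and cokernel. For $j=0$ it is an isomorphism.

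The linear parts of the $y_j$ belong to a $\Z$-basis, so $y_{j+1}$ is not a zero divisor in $A_j$. Since $\lambda'$ is rational, the Rees algebra of the filtration $\fa'_bA_j$ is finitely generated over $A_j$, and hence Noetherian. Its graded ideal with components $y_{j+1}A_j\cap\fa'_bA_j$ is thus generated in bounded degrees. As in the Artin-Rees lemma, this gives a constant $C$ with
$$y_{j+1}A_j\cap\fa'_{b+C}A_j\subset y_{j+1}\fa'_bA_j\quad\text{for all }b.$$
So multiplication by $y_{j+1}$ has negligible kernel on $A_j/\fa'_bA_j$, and by induction on $E^*(\cQ'_b/K_j)$. The Gysin sequence of the circle bundle $\cQ'_b/K_{j+1}\to\cQ'_b/K_j$ now proves the claim for $j+1$.

The claim for $j=n$, together with \eqref{power}, shows that $x^{lk}\in(y)+\fa'_{la''-C}$ in $E_*[[x]]$, with $C$ independent of $l$. Taking valuations in $\KK$ gives $la\ge(la''-C)/(1+\epsilon)$. This is false for large $l$.
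\end{proof}

\section{Formal solutions obstruct displacement}\label{rigid}

\begin{prop}\label{obstruct}
If $\T$ is displaceable, then condition (iii) of Proposition \ref{BU} holds.
\end{prop}

\begin{proof}
Let $H_t$, $0\le t\le1$, be a compactly supported $K$-invariant Hamiltonian which displaces $\tT$ and vanishes for $t$ near $0$ and $1$. Identify $\Delta$ conformally with $\R\times(0,1)$, and consider the equation
$$\partial_su+J\partial_tu=\psi(s)\nabla H_t(u).$$
Here $\psi$ has compact support, increases to $1$, equals $1$ on $[0,L]$, and then decreases. A disk which solves it and has $\omega(u)\le0$ satisfies
$$\int|\partial_su|^2=\omega(u)-\int\psi'(s)H_t(u)\le2\max|H|.$$
So some slice $\gamma=u(s,\cdot)$ has endpoints on $\tT$ and $\|J\dot\gamma-\nabla H_t(\gamma)\|^2_{L^2}\le2\max|H|/L$. For large $L$ this contradicts displacement, by Gronwall's inequality. We have thus found a smooth, compactly supported, $K$-equivariant map $\nu:\Delta\times\C^d\to\C^d$ such that
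\begin{equation}\label{nosol}
\text{no disk with $\omega(u)\le0$ solves }\dbar u=\nu(\zeta,u).
\end{equation}

Suppose that (iii) fails. Choose $\varsigma<1$ such that $\nu$ is supported over $\Delta'=\{|\zeta|\le\varsigma\}$. The Cauchy transform $\mathcal C:L^2(\Delta',\C^d)\to W^{1,2}(\Delta,\C^d)$ is a bounded right inverse of $\dbar$. Outside $\Delta'$ we have $\mathcal Ch=\sum_{j\ge1}h_j\zeta^{-j}$ with $|h_j|\le C\varsigma^j\|h\|$. Take $k=(m,\ldots,m)$, and let $c(h)\in V_k$ be the sum of the first $m$ terms. In the notation of \eqref{split}, put $\mathcal M(B,h)=\nu(\cdot,f_B+\mathcal Ch)\in L^2(\Delta',\C^d)$. We claim that
$$(B,h)\longmapsto\big(c_B-c(h),\ h-\mathcal M(B,h)\big)$$
has a zero with $B\in\cQ_{\lambda\cdot k}$.

Fix $C_1>\sup\|\mathcal M\|$, independent of $m$. On $\{\|h\|\le C_1\}$ the map $\mathcal M$ is continuous with precompact image, by Rellich's theorem. If there were no zero, the norm of the displayed map would therefore be bounded below there by a positive constant. We could then choose a finite-dimensional invariant complex subspace $U$, with orthogonal projection $\pi_U$, such that $(c_B-c(h),h-\pi_U\mathcal M(B,h))$ is nowhere zero for $h\in U$, $\|h\|\le C_1$. On the sphere $\|h\|=C_1$, this equivariant map is linearly homotopic to $(0,h)$ through nowhere zero maps. So the relative Euler class of $(0,h)$ would vanish. That class is $x^k$ times the Thom class of $U$, so (iii) would hold. This proves the claim.

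For such a zero, $u_m=f_B+\mathcal Ch$ solves $\dbar u_m=\nu(\zeta,u_m)$. Near $\partial\Delta$ it equals $w+w'$, where $w=(\rho_i\zeta^{-m}B_i)_i$ and $w'=\sum_{j>m}h_j\zeta^{-j}$. On $\partial\Delta$, the map $w$ takes values in $\tT$, and $w'\to0$ in $C^1$ as $m\to\infty$. Stokes' theorem and an integration by parts give
$$\omega(u_m)=\wt(B)-\lambda\cdot k+\operatorname{Im}\oint\big(\bar w+\tfrac12\bar w'\big)\cdot dw'\le o(1).$$
By \eqref{energy}, the $u_m$ are bounded in $W^{1,2}$. A subsequence converges weakly, while the maps, their traces and $\dbar u_m$ converge in $L^2$. The limit is a disk solving $\dbar u=\nu(\zeta,u)$, and $\omega(u)\le0$ by \eqref{energy}. This contradicts \eqref{nosol}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Suppose that $\T$ is formally balanced and $\T^{(r)}$ is stably displaceable. Then, for a large integer $N$, the product of $\T^{(r)}$ with the equator is displaceable in the toric manifold $X^{(r)}\times S^2$, where $S^2$ has area $2N\lambda_1$. This fiber is formally balanced: send the generator of $H^2(S^2;\Z)$ to $x(D_1)^N$. This contradicts Propositions \ref{obstruct} and \ref{BU}.
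\end{proof}

\section{Construction of displacing isotopies}\label{flexible}

Throughout this section $\T$ is not formally balanced. Proposition \ref{BU} gives $k$ and an equivariant map $\sigma:\cQ_{\lambda\cdot k}\to V:=V_k$, which we normalize by $|\sigma|=4\rho$. Choose $\delta>0$ such that no weight lies in $(\lambda\cdot k,\lambda\cdot k+\delta]$.

\subsection{A Cauchy-Riemann equation with feedback}
By Lemma \ref{classify}, a pole with $|c|>\rho$ admits no disk of finite area. We shall place poles periodically along a wide strip. Whenever one period has small area, $\sigma$ will select a large pole for the next period.

Identify $\Delta$ conformally with the half-plane $\{(s,t):t>0\}$, in such a way that $\{|\zeta|\le1/2\}$ lies in the square $(0,1)^2$. Then $\nu_c=(\partial_s+J\partial_t)p_c$ is supported in this square. By the identity theorem, the map $(s,B)\mapsto(s,u_B(s,\cdot)|_{[1,2]})$ is injective on the compact space $[1,2]\times\cQ_{\lambda\cdot k}$. So there is a continuous equivariant map
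$$g:[1,2]\times C^0([1,2],\C^d)\to V,\qquad|g|\le4\rho,\qquad g\big(s,u_B(s,\cdot)\big)=\sigma(B).$$
To obtain it, extend by Tietze's theorem, average over $K$, and retract to the ball. We apply $g$ to longer paths by restricting them to $[1,2]$.

Choose a smooth function $\kappa\ge0$ supported in $(1,2)$ with $\int\kappa=\log4$. Write $\hat c$ for the point of the ball $\{|c|\le4\rho\}$ nearest to $c\in V$. For $R>2$ put $S^1=\R/2R\Z$, represent $\theta\in S^1$ in $[-R,R)$, and consider the system
\begin{equation}\label{system}
\begin{aligned}
\partial_su&=-J\partial_tu+\nu_{\hat c}(\theta,t),\\
\partial_sc&=\kappa(\theta)\big(g(\theta,u(s,\cdot))-c\big)-(c-\hat c),\\
\partial_s\theta&=1.
\end{aligned}
\end{equation}
A {\em trajectory of length $L$} is a solution in which $u\in W^{1,2}([0,L]\times[0,R],\C^d)$ has traces in $\tT$ on $t=0$ and $t=R$, the functions $c(s)$ and $\theta(s)$ are absolutely continuous, and $|c|\le4\rho$.

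\begin{prop}\label{area}
If $R$ is large enough, there is $L$ such that every trajectory of length $L$ has $\omega(u)\ge1$.
\end{prop}

\begin{proof}
Call a piece of a trajectory on which $\theta$ runs from $-R$ to $R$ a {\em period}, and use $s=\theta$ as a coordinate on it. By \eqref{energy}, a period, or any part of one, has area at least $-C_0$, where $C_0\geq0$ is independent of $R$. On a period, $c$ has a constant value $c_-$ for $s\le1$ and a constant value $c_+$ for $s\ge2$. Solving the linear equation for $c$ gives
$$c_+=\tfrac14c_-+\tfrac34\bar g,$$
where $\bar g$ is a weighted average of $g(s,u(s,\cdot))$ over $1\le s\le2$. Call $c$ {\em large} if $|c|\ge\frac32\rho$. We claim that, for large $R$, every period has the following properties.
\begin{enumerate}[(a)]
\item If $c_-$ is large, the area is at least $C_0+2\delta$.
\item If the area is at most $\delta$, then $c_+$ is large.
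\end{enumerate}

Consider any sequence of periods with $R\to\infty$ and with areas at most some constant $A$. Their Dirichlet integrals are bounded by \eqref{energy}, and their traces on $t=0$ are bounded. After passing to a subsequence, $c_-$ converges to some $c$, and the maps converge weakly in $W^{1,2}$ on bounded parts of the half-plane. They also converge locally uniformly in the interior, because $u-p_{c_-}$ is holomorphic. The limit has finite Dirichlet integral and trace in $\tT$, so it is a disk. It solves $\dbar u=\dbar p_c$, and its area is at most $A$ by \eqref{energy}.

By Lemma \ref{classify}, the limit is some $u_B$, and $|c|\le\rho$. This proves (a). If $A=\delta$, then $B\in\cQ_{\lambda\cdot k}$ by the choice of $\delta$. Thus $\bar g\to\sigma(B)$ and $\liminf|c_+|\ge3\rho-\rho=2\rho$. This proves (b).

Let $\Theta(c)$ be $C_0+\delta$ if $c$ is large, and $0$ otherwise. By (a) and (b), every period has area at least $\delta+\Theta(c_-)-\Theta(c_+)$. The value $c_+$ of one period is the value $c_-$ of the next. So a trajectory containing exactly $N$ complete periods has area at least $(N-1)\delta-3C_0$.
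\end{proof}

\subsection{Removing the critical points of the action}
Fix such an $R$. Let $\mathcal P$ be the set of $W^{1,2}$ paths $\gamma:[0,R]\to\C^d$ with endpoints on $\tT$, equipped with the {\em uniform} topology. Put $\cX=\mathcal P\times V\times S^1$. The right-hand sides of \eqref{system} define a $K$-equivariant vector field $\cV=(\cV_\gamma,\cV_c,1)$ on $\cX$, with $\cV_\gamma\in L^2$. The rate at which it sweeps out area is
$$A=\langle\cV_\gamma,-J\dot\gamma\rangle_{L^2}=\|\dot\gamma\|^2_{L^2}-\langle\nu_{\hat c}(\theta,\cdot),J\dot\gamma\rangle_{L^2}.$$
The last term is continuous on $\cX$, as one sees by integrating by parts. Hence $A_0=A-\langle c,\cV_c\rangle$ is lower semicontinuous. It satisfies
\begin{equation}\label{coercive}
A_0\ge\tfrac12\big(\|\dot\gamma\|_{L^2}^2+|c|^2\big)-C,
\end{equation}
so its sublevel sets are compact.

A {\em test function} is a function on $\cX$ of the form $G(\Pi\gamma,c,\theta)$. Here $\Pi$ is the $L^2$-orthogonal projection onto $Y=Y_0\otimes\C^d$ for some finite-dimensional $Y_0\subset C_c^\infty((0,R),\R)$, and $G(\eta,c,\theta)$ is a smooth bounded function on $Y\times V\times S^1$ with bounded first derivatives. Test functions form a vector space. The derivative
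$$\cV G=\langle\partial_\eta G,\cV_\gamma\rangle_{L^2}+\langle\partial_cG,\cV_c\rangle+\partial_\theta G$$
is continuous on $\cX$, again by integration by parts, and it is $O(1+\|\dot\gamma\|_{L^2}+|c|)$.

We use the following case of the superposition principle.

\begin{thm}[{Ambrosio-Trevisan \cite[Theorem 7.1]{AT}}]\label{super}
Let $\mu$ be a Borel probability measure on $\R^\infty$, and let $\mathbf b$ be a Borel vector field with $\mu$-integrable components. Suppose $\int\mathbf bG\,d\mu=0$ for every bounded smooth function $G$ of finitely many coordinates with bounded gradient. Then, for every $L$, there is a random curve $z:[0,L]\to\R^\infty$ such that each $z(s)$ has law $\mu$, and almost surely the coordinates of $z$ are absolutely continuous and solve $\dot z=\mathbf b(z)$.
\end{thm}

\begin{prop}\label{lyap}
There is a $K$-invariant test function $G$ with $A_0+\cV G>0$ on all of $\cX$.
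\end{prop}

\begin{proof}
By averaging over $K$, it is enough to find any such test function. Suppose there is none. Let $\mathcal G$ be the convex hull of $0$ and finitely many test functions. By \eqref{coercive}, the functions $A_0+\cV G$ with $G\in\mathcal G$ are all positive outside one compact set. Each of them is nonpositive somewhere on that set. By the minimax theorem, that set carries a probability measure $\mu$ with
\begin{equation}\label{measure}
\int(A_0+\cV G)\,d\mu\le0
\end{equation}
for all $G\in\mathcal G$.

The probability measures with $\int A_0\,d\mu\le0$ form a tight closed set, which is therefore weakly compact. Each $\cV G$ is uniformly integrable on this set by \eqref{coercive}, so \eqref{measure} is a closed condition. By the finite intersection property, one measure $\mu$ satisfies \eqref{measure} for all test functions. Replacing $G$ by its real multiples gives
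$$\int\cV G\,d\mu=0\quad\text{for all }G,\qquad\int A_0\,d\mu\le0.$$

For $|c|>4\rho$ we have $\langle c,\cV_c\rangle<0$. Testing with a function of $|c|$ which is constant up to $4\rho$ and has positive derivative afterwards, we see that $|c|\le4\rho$ almost everywhere. Testing with a function equal to $|c|^2/2$ near this ball then gives $\int A\,d\mu=\int A_0\,d\mu\le0$.

Map $\cX$ to $\R^\infty$ using $c$, the point $e^{\pi\sqrt{-1}\theta/R}$, and the coefficients of $\gamma$ in an orthonormal basis of $L^2$ consisting of smooth compactly supported functions. This is a continuous injection of a $\sigma$-compact space, hence a Borel isomorphism onto a Borel set. Extend $\cV$ by zero and apply Theorem \ref{super}, with $L$ as in Proposition \ref{area}. We obtain a random curve $(u(s,\cdot),c(s),\theta(s))$.

By \eqref{coercive}, $\|\dot\gamma\|_{L^2}^2$ is $\mu$-integrable. So almost surely $\partial_tu\in L^2([0,L]\times[0,R])$. The equations for the coefficients say that $\partial_su=\cV_\gamma$ weakly, so $u\in W^{1,2}$. Almost every slice lies in $\mathcal P$, which gives the condition on the traces. Thus the curve is almost surely a trajectory of length $L$. Its expected area is $L\int A\,d\mu\le0$, contradicting Proposition \ref{area}.
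\end{proof}

Fix this $G$. Since
$$A_0+\cV G=\langle\partial_\eta G-J\dot\gamma,\cV_\gamma\rangle_{L^2}+\langle\partial_cG-c,\cV_c\rangle+\partial_\theta G,$$
no point of $\cX$ satisfies
\begin{equation}\label{nocrit}
J\dot\gamma=\partial_\eta G,\qquad c=\partial_cG,\qquad\partial_\theta G=0,
\end{equation}
where the derivatives are evaluated at $(\Pi\gamma,c,\theta)$.

\subsection{Proof of Theorem \ref{main}(1)}
We first express \eqref{nocrit} as a Lagrangian intersection problem. Consider the real orthogonal $K$-representation $U=Y\oplus Y\oplus V$, with points $w=(\xi,\eta,c)$ and the invariant nondegenerate quadratic form
$$S(w)=-\langle\xi,\eta\rangle_{L^2}-\tfrac12|c|^2.$$
The subspaces $\Lambda_0=\{p=0\}$ and $\Lambda_1=\{p=\nabla S(w)\}$ of $T^*U$ are transverse, invariant and Lagrangian. On $\C^d\times T^*U\times T^*S^1$ define the invariant Hamiltonian
$$H_t=\psi(z)\langle\xi(t),z\rangle+R^{-1}G(\eta,c,\theta),\qquad0\le t\le R,$$
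where $\psi$ is a compactly supported radial function equal to $1$ on a large ball. The derivatives $\partial_wH$ and $\partial_\theta H$ are bounded.

\begin{lem}\label{nochord}
If the ball is large enough, no orbit of $H$ starts on $\tT\times\Lambda_0\times S^1$ and ends on $\tT\times\Lambda_1\times S^1$.
\end{lem}

\begin{proof}
Along an orbit, $w$ and $\theta$ are constant. Let $\gamma$ be its $\C^d$-component. The boundary conditions say that $\int_0^R\partial_wH\,dt+\nabla S(w)=0$ and $\partial_\theta G=0$. The first of these means
$$\eta=\Pi(\psi(\gamma)\gamma),\qquad\xi=\partial_\eta G,\qquad c=\partial_cG.$$
In particular $\|\xi\|_{L^2}\le\sup|\partial_\eta G|$. As long as $\gamma$ stays inside the ball, it solves $J\dot\gamma=\xi$. So it never leaves a ball of radius greater than $\rho+\sqrt R\sup|\partial_\eta G|$. Then $(\gamma,c,\theta)$ solves \eqref{nocrit}, which is impossible.
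\end{proof}

It remains to replace $T^*U$ by copies of $\C^d$. We distribute the motion in $T^*U$ over many copies, so that each of them moves very little.

Choose $m$ with $N:=md-\dim K\ge\dim U$. We may assume $\dim U=N$: add a trivial summand to $U$ on which $H$ does not depend, and extend $S$ to it nondegenerately. Lemma \ref{nochord} still holds. Since $K$ is a subtorus of $T^{md}$, we have $\tT^m\cong K\times T^N$ equivariantly. Action-angle coordinates identify an invariant neighborhood $\mathcal O$ of $\tT^m$ in $(\C^d)^m$ with a neighborhood of the zero section in $T^*K\times T^*T^N$. Write its points as $(h,\tau,b)$, with $h\in K$, $\tau\in\mathfrak k^*$ and $b\in T^*T^N$.

Let $\ell_0\subset T^*T^N$ be the zero section, and let $\ell_1$ be the graph of the differential of a small Morse function. A $K$-invariant Hamiltonian isotopy supported in $\mathcal O$ carries $\tT^m=K\times\ell_0$ to $K\times\ell_1$. Each of the finitely many points of $\ell_0\cap\ell_1$ has a Darboux chart with values in $T^*U$ which sends $\ell_0$ into $\Lambda_0$ and $\ell_1$ into $\Lambda_1$. Let $\alpha:T^*T^N\to T^*U$ be a smooth compactly supported map which agrees with these charts near these points. For $l\ge1$ define the equivariant map
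$$\Phi:\mathcal O^l\to T^*U,\qquad\Phi=\frac1{\sqrt l}\sum_{j=1}^lh_j\cdot\alpha(b_j).$$
Let $\widetilde H$ be the pullback of $H$ to $\C^d\times\mathcal O^l\times T^*S^1$ by $\Phi$. It is $K$-invariant. Put
$$\mathcal L_i=\tT\times(K\times\ell_i)^l\times S^1,\qquad i=0,1.$$

Along an orbit of $\widetilde H$ the $h_j$ are constant, because $\widetilde H$ does not depend on the $\tau_j$. Since $\partial_wH$ is bounded, each $\tau_j$ and each $b_j$ has speed at most $C/\sqrt l$, with $C$ independent of $l$. So, for large $l$, the orbits starting on $\mathcal L_0$ exist up to time $R$ and fill a compact invariant subset of the domain. We cut $\widetilde H$ off invariantly outside a neighborhood of that subset.

Suppose that one of these orbits ends on $\mathcal L_1$. Then each $b_j$ travels from $\ell_0$ to $\ell_1$ along a path of length at most $CR/\sqrt l$. For large $l$, such a path stays in a region where $\alpha$ is one of the Darboux charts. Where this holds for all $j$, the map $\Phi$ is Poisson: each of its $l$ summands contributes $1/l$ times the standard bracket of $T^*U$. The orbit therefore projects to an orbit of $H$. Since $\Lambda_0$ and $\Lambda_1$ are invariant linear subspaces, the projected orbit starts on $\tT\times\Lambda_0\times S^1$ and ends on $\tT\times\Lambda_1\times S^1$. This contradicts Lemma \ref{nochord}.

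Thus the flow of $\widetilde H$ moves $\mathcal L_0$ off $\mathcal L_1$. Compose it with the inverse of the invariant isotopy carrying $\mathcal L_0$ to $\mathcal L_1$. The result is a $K$-invariant Hamiltonian isotopy displacing $\mathcal L_0=\tT^{1+ml}\times S^1$. By Section \ref{quot}, $\T^{(r)}$ is stably displaceable for all $r\ge1+ml$. \qed

\section{Consequences and discussions}\label{comments}

\subsection{The non-displaceable locus}
The manifold $X^{(r)}$ does not depend on the choice of $\T$. On a Lagrangian fiber of $X^{(r)}$ which is not of the form $\T^{(r)}$, two copies of some coordinate have different moduli. Their transposition lies in a connected group $U(r)$ commuting with $K$, and it displaces that fiber.

\begin{proof}[Proof of Corollary \ref{cor_poly}]
Stable displaceability is an open condition, and it passes from $r$ to $r+1$. So the $\mathcal N_r$ are closed and decreasing. Their intersection is $\mathcal N$ by Theorem \ref{main}, and the assertion about compact subsets follows.

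On a compact polytope in $P^{\mathrm{int}}$, one integer $N$ satisfies $(N+1)\lambda_{\min}>\lambda_{\max}$. By the proof of Lemma \ref{trunc}, being formally balanced is then an existential condition on the valuations of finitely many polynomials with integer coefficients. We may take $\KK$ algebraically closed with value group $\R$. Algebraically closed valued fields admit quantifier elimination with a sort for the value group \cite[Theorem 2.1.1]{HHM}. So the condition is a Boolean combination of linear inequalities in the $\lambda_i$ and the valuations of finitely many primes. These valuations range over $[0,\infty]$, with at most one of them nonzero. Eliminating them leaves a Boolean combination of linear inequalities in the $\lambda_i$, which are affine functions on $P$. A compact set of this kind is a finite union of polytopes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_add}]
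Lemma \ref{trunc} with $N=1$ reduces us to the additive formal group law, for which \eqref{fcrit} is \eqref{crit}. Now apply Theorem \ref{main}.
\end{proof}

\subsection{An example}
Consider the Fano manifold $\mathbb P(\mathcal O\oplus\mathcal O(2))$ over $\mathbb P^7$, a higher-dimensional relative of the Hirzebruch surface $\mathbb F_2$. Its toric divisors have classes $h$ (eight times), $e$ and $e-2h$, where $h$ and $e$ generate the K\"ahler cone. For $0<t<4s$, the respective areas $s$, $t+1$ and $t$ determine the K\"ahler class $(8s-2t)h+(2t+1)e$ and a fiber $\T_{s,t}$.

A product $\prod_j\T_{s_j,t_j}$ is formally balanced exactly when a single $F$ has points $x_j$ with $\val(x_j)=s_j$ and $\val[2]_F(x_j)=t_j$. For every formal group law,
$$[2]_F(x)=2x+bx^2+2b'x^3+O(x^4)$$
with $b$ and $b'$ in the valuation ring. Put $A=\val(2)$ and $A'=\val(b)$, both in $[0,\infty]$. Since $t_j<4s_j$, it is necessary that
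$$\min\{t_j,\ A+s_j,\ A'+2s_j\}\quad\text{is attained at least twice for every }j.$$
Conversely, suppose that such $A$ and $A'$ exist. Take $F(x,x')=x+x'+bxx'$ over an algebraically closed field with value group $\R$, $\val(2)=A$ and $\val(b)=A'$. For any $w_j$ of valuation $t_j$, the Newton polygon of $bx^2+2x-w_j$ supplies the required root $x_j$.

So the product is formally balanced if and only if all the points $(s_j,t_j)$ lie on one tropical curve of this family. For finite $A$ and $A'$, the curve consists of three rays from a common vertex: one of slope $2$ going left, one of slope $1$ going right, and one going vertically up. Otherwise it is a line of slope $1$ or $2$, or is empty.

Any two of the points $(2,7)$, $(4,10)$ and $(6,13)$ lie on such a curve. All three do not, since a line of slope $3/2$ meets the curve at most twice. Hence the product of any two of $\T_{2,7}$, $\T_{4,10}$ and $\T_{6,13}$ is stably non-displaceable however often the facets are repeated, while the product of all three becomes stably displaceable. None of these fibers solves \eqref{crit} over the complex Novikov field, since that would force $t=s$.

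\subsection{The remaining question}\label{discuss}
Repetition of facets enters the proof of Theorem \ref{main}(1) only at the last step. The Hamiltonian of Lemma \ref{nochord} exchanges $K$-momentum between $\C^d$ and $T^*U$, and the additional copies of $\C^d$ absorb this momentum. If $G$ could be chosen to depend only on quantities fixed by $K$, no such exchange would occur. We do not know whether this is always possible, or whether every fiber which is not formally balanced is already stably displaceable in $X$.

\end{document}
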